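\documentclass{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thesection.\arabic{thm}\ }}{\medskip}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1}:\ }{\hfill$\square$\medskip}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\def\eq#1{{\rm(\ref{#1})}}
\def\R{{\mathbb R}}
\def\Sp{{\mathcal S}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\la{\langle}
\def\ra{\rangle}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}

\begin{document}

\title{A Complete Minimal Submanifold with\\ Non-unique Tangent Cones at Infinity}
\author{Claude}
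\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\large\bf Abstract}
\end{center}

\noindent We construct a complete, nonsingular, properly immersed minimal submanifold of a Euclidean space which has Euclidean volume growth and uncountably many pairwise non-congruent tangent cones at infinity. Its cross-sections are obtained from a family of compact minimal submanifolds with \emph{conical singularities} by gluing in an \emph{asymptotically conical} minimal hypersurface at a scale $t$. As the radius tends to infinity, the cross-section travels infinitely often round a fixed loop in this family, and $t$ is multiplied by $e^{-2\pi/\sqrt7}$ on each circuit.

\section{Introduction}

A minimal submanifold of Euclidean space with Euclidean volume growth looks like a cone at every large scale, by the monotonicity formula. It is a long-standing question whether it must look like the \emph{same} cone at all large scales.

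The answer is yes if one of the cones has multiplicity one and a smooth link, by the work of Allard and Almgren \cite{AA} and Simon \cite{Simon1}, \cite{Simon2}. Uniqueness theorems for special cones with singular links are due to Simon \cite{Simon3}, Sz\'ekelyhidi \cite{Sz}, Collins and Li \cite{CL} and Li \cite{Li}, among others. For surfaces in $\R^3$, uniqueness at infinity was conjectured by Meeks; see \cite{Gallagher}. The counterexamples known to us concern other classes of objects: positive closed currents \cite{Kiselman}, stationary varifolds with non-integer densities \cite{Kolar}, and harmonic maps into non-analytic targets \cite{White}. We show that the answer is no for smooth minimal submanifolds.

\subsection{Motivation}

Our method comes from Lotay's desingularization of coassociative 4-folds \cite{Lotay}. There a conical singularity is replaced by an asymptotically conical (AC) model dilated by $t$, and the two are joined at an intermediate radius. The error is then removed by a contraction, using weighted estimates whose constants do not depend on $t$. We apply this idea to the \emph{link} of a cone, and let the gluing data vary with the distance from the vertex.

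The AC model we use, due to Alencar \cite{Alencar}, oscillates about its cone. It can be glued in only when the phase of the oscillation matches a phase determined by the singular link, and this restricts $t$ to a geometric sequence. Hsiang \cite{Hsiang1}, \cite{Hsiang2} used such oscillations to find sequences of minimal hypersurfaces in spheres with a singular limit.

We arrange for the singular links to form a two-parameter family on which the phase is not constant. The obstruction to gluing then moves the cross-section along the gradient of the phase. At one point of the family there is a resonance, of the kind described by Fano \cite{Fano}. A path which goes \emph{round} this point increases the phase by $\pi$, whereas a path which goes \emph{through} it along an axis of symmetry sees no jump. So the phase can increase for ever along a closed loop.

\subsection{Summary}

In $\S$\ref{s2} we use a torus action, in the manner of Hsiang and Lawson \cite{HL}, to reduce the problem to one about weighted minimal 6-folds in a cylinder. In $\S$\ref{s3} we describe the singular links, their phase and the AC model. The gluing, and the estimates which are uniform in $t$, occupy $\S$\ref{s4}.

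In $\S$\ref{s5} we assemble the glued links into an approximate solution which makes one circuit of the loop. The main analytic result, a right inverse for its linearised operator, is proved in $\S$\ref{s6}. In $\S$\ref{s7} we correct each circuit to an exact solution, cap off the first one, and join them all. This gives our main theorem.

\begin{thm}\label{main}
For some integers $m<m'$ there is a connected, complete, properly immersed $m$-dimensional minimal submanifold of\/ $\R^{m'}$, smooth and without boundary, which has Euclidean volume growth and uncountably many pairwise non-congruent tangent cones at infinity.
\end{thm}

\begin{remark}
The dimension and codimension are very large. The theorem says nothing about hypersurfaces, about area-minimizing submanifolds, or about tangent cones at a finite point.
\end{remark}

\begin{dfn}
A properly immersed $m$-fold $M$ has \emph{Euclidean volume growth} if its volume in the ball $B(0;R)$, counted with multiplicity, is $O(R^m)$. A \emph{tangent cone at infinity} is a varifold limit of $R_j^{-1}M$ for a sequence $R_j\rightarrow\infty$.
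\end{dfn}

\begin{remark}[Notes]
\begin{itemize}\item[]
\item[(a)] There are three parameters: a small number $c$, a scale $t$ which is small depending on $c$, and an integer $m\leq t^{-2}$. Constants $C_0$ depend on none of them. Constants $C$ may depend on $c$, but not on $t$ or $m$. The symbol $o(1)$ refers to $t\rightarrow0$ with $c$ fixed.
\item[(b)] A norm without a subscript is an $L^2$ norm, or the associated operator norm.
\end{itemize}
\end{remark}

\section{Weighted minimal submanifolds}\label{s2}

\subsection{Basic definitions}

\begin{dfn}\label{weight}
Write points of $\R^{19}$ as $p=(x_1,x_2,x_3,x'_1,x'_2,x'_3,x_0)$ with $x_i,x'_i\in\R^3$ and $x_0\in\R$, and let $\Sp$ be the unit sphere. The three factors of $G={\rm O}(3)\times{\rm O}(3)\times{\rm O}(1)$ act on the $x_i$, the $x'_i$ and $x_0$ respectively.

Another copy of ${\rm O}(3)$, commuting with $G$, acts on the index $i\in\{1,2,3\}$. Let $\varsigma$ be the element which exchanges the indices 1 and 2. For $e\in S^2$ and $\eta\in T_eS^2$, let $Z_\eta$ be the Killing field on $\Sp$ generated by $\eta e^T-e\eta^T$.

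For a symmetric matrix $B$ put $\ell_B=\sum B_{ij}(x_i\cdot x_j-x'_i\cdot x'_j)$. Our \emph{weight} on $\Sp$ is
\begin{gather*}
W=\exp f=(1-\ell_{B_1}^2)^{d/2}(1-\ell_{B_2}^2)^{1/2},\\
B_1=\textstyle\frac{24}{25}\,{\rm diag}(1,-1,0),\qquad B_2=b_2\,{\rm diag}(1,1,-\tan^2\theta_b).
\end{gather*}
The integer $d$ and the numbers $b_2$, $\theta_b$ are chosen in $\S$\ref{s3}, with the entries of $B_2$ in $(-1,1)$. So $W$ is smooth, positive and invariant under $G$ and $\varsigma$.
\end{dfn}

\emph{All submanifolds of $\Sp$ and $\R\times\Sp$, and all normal fields on them, are taken to be $G$-invariant.} Integrals over them include the factor $W$.

A compact 5-fold $N\subset\Sp$ has weighted mean curvature $H_W=H-(\nabla f)^\perp$. Its derivative under a normal variation $v$ is given by the self-adjoint \emph{Jacobi operator}
$$Jv=\Delta^\perp v+\nabla_{(\nabla f)^\top}v+\textstyle\sum\la A_{ij},v\ra A_{ij}+5v-(\nabla_v\nabla f)^\perp,$$
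where $A_{ij}$ is the second fundamental form. Moving $N$ by an isometry is equivalent to moving $f$. Hence, for $Z=Z_\eta$ with $|\eta|=1$,
\begin{equation}\label{killing}
\int_N\la H_W,Z\ra=-\int_NZf,\qquad JZ^\perp=-\big(\nabla(Zf)\big)^\perp+O\big(|H_W|+|Z||\nabla H_W|\big).
\end{equation}

\begin{dfn}
Let $s$ be the first coordinate on $\R\times\Sp$. A \emph{solution} is a 6-fold in $\R\times\Sp$ which is minimal for the weight $e^{ms}W$. We write $\cL$ for the Jacobi operator of a 6-fold with respect to this weight. Its formal adjoint with respect to the weight $W$ alone is $\cL^*=e^{ms}\cL e^{-ms}$.
\end{dfn}

\subsection{Elementary results}

Let $\mathcal{D}$ be the set of $a\in(-1,1)$ for which $1+a$ and $1-a$ are squares of rationals. It contains $0$ and $\pm\frac{24}{25}$. It is dense, because $1\pm\sin2\alpha=(\cos\alpha\pm\sin\alpha)^2$.

\begin{prop}\label{lift}
Suppose that the entries of $B_2$ lie in $\mathcal{D}$ and that $m\geq 2d+8$. There is a map $F:\R^{19}\times T^{m-6}\rightarrow\R^{m'}$, with $|F(p,\vartheta)|=|p|$, such that for any solution $M$ the map $(s,p,\vartheta)\mapsto F(e^sp,\vartheta)$ is a minimal immersion of $M\times T^{m-6}$. Its volume form is $e^{ms}W\,dV_M\,d\vartheta$.
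\end{prop}

\begin{proof}
Let $Q_1,\ldots,Q_{m-6}$ be the following quadratic forms: $d$ copies of each of $|p|^2\pm\ell_{B_1}$, one of each of $|p|^2\pm\ell_{B_2}$, and $m-2d-8$ copies of $|p|^2$. If $p_i$ runs over the seven blocks of $p$, then $Q_a=\sum_i\lambda_{ai}^2|p_i|^2$ with $\lambda_{ai}$ positive and rational. Define
$$F(p,\vartheta)=\Big(p_i\otimes\textstyle\bigotimes_a(\cos\lambda_{ai}\vartheta_a,\sin\lambda_{ai}\vartheta_a)\Big)_i,$$
which is periodic in each $\vartheta_a$.

Regard $M$ as a submanifold of $\R^{19}\setminus\{0\}$ via $(s,p)\mapsto e^sp$. It is minimal for the weight $\Pi=\prod Q_a^{1/2}$, and the metric induced by $F$ is $g_M+\sum Q_ad\vartheta_a^2$. So $F$ is harmonic precisely when
$$\Delta_Mp_i+\la\nabla^M\log\Pi,\nabla^Mp_i\ra=\textstyle\sum_a\lambda_{ai}^2Q_a^{-1}p_i\quad\text{for all $i$}.$$
This reads $H+(\nabla\log\Pi)^\top=\nabla\log\Pi$, which is the equation satisfied by $M$.
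\end{proof}

Suppose now that $M=\bigcup_s\{s\}\times N_s$. Let $V$ be the normal velocity of $N_s$ and let $\nabla_s$ be the normal connection along the normal trajectories. We identify $v\in\nu(N_s)$ with $\hat v=v-\la v,V\ra\partial_s\in\nu(M)$.

\begin{lemma}\label{slices}
The 6-fold $M$ is a solution if and only if
\begin{equation}\label{Meq}
\mathcal{M}:=H_W+mV+(1+|V|^2)^{-1}\nabla_sV=0.
\end{equation}
For any such 6-fold, solution or not, $\cL=\nabla_s^2+m\nabla_s+J-\la H_W,V\ra\nabla_s+\mathcal{R}$. Here $\mathcal{R}$ has order two, and its coefficients are at least quadratic in $V$ and its derivatives and at most linear in $m$.
\end{lemma}

\begin{proof}
The induced metric is $(1+|V|^2)ds^2+g_{N_s}$. The $\hat v$ components of the second fundamental form are $\la A_{ij},v\ra$, $\la\nabla_iV,v\ra$ and $\la\nabla_sV,v\ra$. Also $\hat v(ms+f)=vf-m\la v,V\ra$. This gives \eq{Meq}.

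These formulae show that the metric and the potential in $\cL$ differ from those of $\nabla_s^2+J$ by quadratic terms. So does the normal connection, since $\la\nabla\hat v,\hat w\ra=\la\nabla v,w\ra+\la w,V\ra\, d\la v,V\ra$. Finally, the logarithmic $s$-derivative of $e^{ms}W\,dV_{N_s}$ is $m-\la H_W,V\ra$.
\end{proof}

\section{Conical singularities and asymptotically\\ conical behaviour}\label{s3}

\subsection{The singular links}

\begin{dfn}
For $e\in S^2$ define $\iota_e:\R^7\rightarrow\R^{19}$ by $\iota_e(x,x',x_0)=(e\otimes x,e\otimes x',x_0)$. Let $\Sp_e=\iota_e(S^6)$ and
$$N_e=\big\{\iota_e\big(2^{-1/2}\omega\sin r,\,2^{-1/2}\omega'\sin r,\,\pm\cos r\big):\omega,\omega'\in S^2,\ 0\leq r\leq\textstyle\frac\pi2\big\}.$$
This minimal hypersurface of $\Sp_e$ has a singularity at each pole $r=0$, modelled on the cone $\{|x|=|x'|\}\subset\R^6$.
\end{dfn}

Every $\ell_B$ vanishes on $N_e$, so $f$, $df$ and $H_W$ do too. An invariant normal field on $N_e$ has the form
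$$v=2^{-1/2}\big((u^\circ+u)\otimes\omega,\,(u^\circ-u)\otimes\omega',\,0\big),\qquad u(r)\in\R^3,\quad u^\circ(r)\in e^\perp.$$
It is \emph{even}, meaning that its $r$-derivative vanishes at $\frac\pi2$. The second fundamental form of $N_e$ in $\Sp_e$ has squared norm $4/\sin^2r$, and $d\ell_B(v)=2\sin r\,(Be\cdot u)$. So $J$ acts on $u^\circ$ and $u$ respectively by
\begin{align*}
J^\circ&=\partial_r^2+4\cot r\,\partial_r+5-4\sin^{-2}r,\\
J_e&=J^\circ+8\sin^{-2}r\;ee^T+\sin^2r\;\Gamma(e),
\end{align*}
where $\Gamma(e)=4d\,(B_1e)(B_1e)^T+4(B_2e)(B_2e)^T$. The field $Z_\eta$ has $u=0$ and $u^\circ=\eta\sin r$.

Put $\beta=\sqrt7/2$. The indicial roots of $J_e$ at $r=0$ are $-\frac32\pm i\beta$ along $e$, and $1$ and $-4$ along $e^\perp$. Let $\mathcal{V}_e$ be the space of solutions of $J_e\psi=0$ on $(0,\frac\pi2]$, not necessarily even, which are $O(r^{-3/2})$. By the method of Frobenius it is 4-dimensional and depends smoothly on $e$ and $\theta_b$. Its elements satisfy
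$$\psi=\Re\big(z(\psi)\,r^{-3/2+i\beta}\big)e+O(r^{1/2}),\qquad z(\psi)\in\mathbb{C},$$
with corresponding bounds on derivatives.

Write $\lla\psi,\chi\rra=\int_0^{\pi/2}\psi\cdot\chi\,\sin^6r\,dr$. Let $e$ and $\chi\in\mathcal{V}_e$ depend on a parameter, and let a dot denote the derivative in any orthonormal moving frame whose first vector is $e$. Then $J_e\dot\chi=-\sin^2r\,\dot\Gamma\chi$. Green's formula gives, for $\psi\in\mathcal{V}_e$,
\begin{equation}\label{green}
-\lla\psi,\dot\Gamma\chi\rra=(\psi\cdot\dot\chi'-\dot\chi\cdot\psi')\big(\textstyle\frac\pi2\big)+\beta\Im\big(\overline{z(\psi)}\,z(\dot\chi)\big).
\end{equation}

\subsection{The phase}

Let $w$ be an even scalar solution of $(J^\circ+8\sin^{-2}r)w=0$, scaled so that $z_w=z(we)$ has modulus one.

Let $0=\mu_0<\mu_1<\cdots$ be the values of $\mu$ for which $(J^\circ+\mu\sin^2r)\xi=0$ has an even solution $\xi_j=O(r)$. The substitution $\xi=y\sin r$ turns this equation into $y''+6\cot r\,y'+\mu\sin^2r\,y=0$, an eigenvalue problem for zonal functions on $S^7$. So we may take the $\xi_j$ to be an orthonormal basis for $\lla\,,\rra$, and write $w=\sum c_j\xi_j$. As $w$ is not a multiple of $\sin r$, we can fix $j\geq1$ with $c_j\neq0$. Put $\xi=\xi_j$.

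Choose $d$ so that $\mu=4d(\frac{24}{25})^2$ exceeds $\mu_j$, and define $\theta_*\in(0,\frac\pi2)$ by $\mu\sin^2\theta_*=\mu_j$. Choose $b_2\in\mathcal{D}$ with $0<4b_2^2\tan^2\theta_*<\mu_1$ and $|b_2|\tan^2\theta_*<1$. The angle $\theta_b$ will be close to $\theta_*$.

We use coordinates
$$e=\cos\delta\,\big(2^{-1/2}\sin\theta,\,2^{-1/2}\sin\theta,\,\cos\theta\big)+\sin\delta\,\big(2^{-1/2},\,-2^{-1/2},\,0\big)$$
and the associated orthonormal frame $(e,e_\theta,e_\delta)$. Then $\varsigma$ acts by $\delta\mapsto-\delta$. We call $\{\delta=0\}$ the \emph{axis}. Let $e_*$ and $b$ be its points with $\theta=\theta_*$ and $\theta=\theta_b$. From now on $e$ lies in a small fixed disc about $e_*$.

In our frame the first term of $\Gamma$ is $\mu\,\mathbf{a}\mathbf{a}^T$, where
$$\mathbf{a}=(\sin2\delta\sin\theta,\ \sin\delta\cos\theta,\ \cos2\delta\sin\theta).$$
At the \emph{base point} $e=b=e_*$ we have $\Gamma={\rm diag}(0,4b_2^2\tan^2\theta_*,\mu_j)$. There, the map $\psi\mapsto\psi'(\frac\pi2)$ on $\mathcal{V}_e$ has kernel spanned by $we$ and $\xi e_\delta$, and image spanned by $e$ and $e_\theta$.

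Hence $we$ and $\xi e_\delta$ extend to smooth families $U,\Xi\in\mathcal{V}_e$ whose derivatives at $\frac\pi2$ are multiples of $e_\delta$. We take $U$ invariant and $\Xi$ anti-invariant under $\varsigma$. After adding a multiple of $\delta U$ to $\Xi$ we have, for real functions $q_i$ which are even in $\delta$,
$$U'(\textstyle\frac\pi2)=\delta q_1e_\delta,\qquad\Xi'(\frac\pi2)=q_2e_\delta,\qquad z(\Xi)=i\delta q_3z(U).$$
Thus $u_e=q_2U-\delta q_1\Xi$ is an even Jacobi field on $N_e$. Let $\phi_0=\arg z(U)$.

\begin{prop}\label{phase}
At the base point $q_1$, $q_3$ and $\partial_\theta q_2$ are nonzero. On the axis, $q_2$ vanishes only at $e_*$, and $\partial_\theta\phi_0=(\theta_b-\theta)\gamma$ for a smooth positive function $\gamma(\theta,\theta_b)$.
\end{prop}

\begin{proof}
At the base point
\begin{equation}\label{coupling}
\lla\xi e_\delta,(\partial_\delta\Gamma)we\rra=2\mu_jc_j\neq0,
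\end{equation}
and $\lla\xi e_\delta,(\partial_\theta\Gamma)\xi e_\delta\rra=\mu\sin2\theta_*\neq0$. Apply \eq{green} to $\partial_\delta$, with $(\psi,\chi)=(\Xi,U)$ and then $(U,\Xi)$. This gives $q_1\neq0$ and $q_3\neq0$. Applying it to $\partial_\theta$ with $\psi=\chi=\Xi$ gives $\partial_\theta q_2\neq0$. On the axis the $e_\delta$ equation decouples and does not involve $\theta_b$, so $q_2(e_*)=0$ for every $\theta_b$.

On the axis the remaining block of $\Gamma$ is $(a_1,a_2)^T(a_1,a_2)$, where $a_1=2B_2e\cdot e$ has a simple zero at $b$ and $0<a_2^2<\mu_1$. Up to scale,
$$U=we+a_1a_2\textstyle\sum_l c_l(\mu_l-a_2^2)^{-1}\xi_l\,e_\theta+O(a_1^2).$$
Now \eq{green} with $\psi=\chi=U$ yields
$$\beta\,\partial_\theta\phi_0=-2a_1\,\partial_\theta a_1\textstyle\sum_lc_l^2\,\mu_l(\mu_l-a_2^2)^{-1}+O(a_1^2).$$
The sum is positive, since $\mu_0=0$ and $c_j\neq0$.
\end{proof}

\begin{dfn}
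Put $q=-q_2/(q_1q_3)$, so that $z(u_e)=-q_1q_3\,z(U)(q+i\delta^2)$. Let $\epsilon=\pm(\theta-\theta_*)$, with the sign for which $\partial_\epsilon q>0$. We place $b$ at $\epsilon=c$, where $c>0$ is small and such that $b_2\tan^2\theta_b\in\mathcal{D}$. For $e\neq e_*$ let $D(e)=|q+i\delta^2|$, and define the \emph{phase}
$$\phi=\phi_0+\arg(q+i\delta^2),\qquad\arg\in[0,\pi].$$
On the axis, $\phi=\phi_0$ for $\epsilon>0$ and $\phi=\phi_0+\pi$ for $\epsilon<0$. The \emph{wedge} is the set $\{-2c<\epsilon<0,\ |\delta|<c|\epsilon|\}$.
\end{dfn}

\begin{lemma}\label{loop}
For small $c$, the point $b$ is a nondegenerate saddle of $\nabla\phi$, stable along the axis. The branch of its unstable manifold with $\delta>0$ enters the wedge in finite time, staying in $\{0<|e-e_*|<C_0c\}$. In the wedge,
\begin{equation}\label{wedge}
c/C_0\leq\partial_\epsilon\phi\leq C_0c\quad\text{and}\quad\delta^{-1}\partial_\delta\phi\leq-1/(C_0|\epsilon|).
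\end{equation}
\end{lemma}

\begin{proof}
We have $D^2\nabla\phi=D^2\nabla\phi_0+q\nabla\delta^2-\delta^2\nabla q$. With Proposition \ref{phase} this gives \eq{wedge}. It also shows that the Hessian at $b$ is ${\rm diag}(-\gamma,\,2/q+O(1))$.

Put $(\epsilon,\delta)=c(E,\Delta)$. Up to a positive constant factor, $D^2\nabla\phi$ becomes $(-\Delta^2,2E\Delta)+O(c)$. The error is smooth on compact sets and its second component is divisible by $\Delta$. The point $(1,0)$ is a zero for every $c$, with eigenvalues near $0$ and $2$. Strong unstable manifolds vary continuously. So as $c\rightarrow0$ our branch follows the half ellipse $2E^2+\Delta^2=2$ to any given small neighbourhood of $(-1,0)$.

There $\dot\Delta\leq-\Delta$ and $|\dot E|\leq C_0(\Delta^2+c)$. After a further time $2\log(1/c)$ we have $\Delta\leq c^2$ and $|E+1|<\frac12$, so the branch is in the wedge.
\end{proof}

By \eq{wedge} the branch then reaches $e_*$. The segment of the axis from $e_*$ to $b$ closes it up to a loop.

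\subsection{The AC hypersurface}

The following is contained in the work of Alencar \cite{Alencar}. We recall the argument because we need the asymptotics.

\begin{prop}\label{AC}
There is a smooth, embedded, ${\rm O}(3)\times{\rm O}(3)$-invariant minimal hypersurface $A\cong\R^3\times S^2$ in $\R^6$ which, outside a compact set, is the normal graph over $\{|x|=|x'|\}$ of a function
$$a(r)=a_0\Re(r^{-3/2+i\beta})+O(r^{-4}),\qquad a_0>0,$$
with corresponding bounds on derivatives.
\end{prop}

\begin{proof}
Take the profile curve $(|x|,|x'|)=r(\cos\alpha,\sin\alpha)$ which leaves $\{\alpha=0\}$ orthogonally. Let $\vartheta$ be the angle it makes with the radial direction. With a dot denoting $r$ times the derivative in arclength, the equations are
$$\dot\alpha=\sin\vartheta,\qquad\dot\vartheta=4\cot2\alpha\cos\vartheta-5\sin\vartheta.$$
The quantity $\sin^22\alpha\cos\vartheta$ starts at zero and has derivative $5\sin^22\alpha\sin^2\vartheta$. So $r$ increases and $(\alpha,\vartheta)\rightarrow(\frac\pi4,0)$. This point is a focus with eigenvalues $-\frac52\pm i\beta$. A non-constant orbit converging to it agrees, up to a quadratic error, with a nonzero solution of the linearised system. A dilation makes the coefficient $a_0$ positive.
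\end{proof}

\section{Desingularization: stage 1}\label{s4}

\subsection{Constructing {\boldmath $\tilde N(e,t)$}}

Put $\kappa=a_0t^{5/2}$. The leading term of $tA$ is $\kappa\Re(t^{-i\beta}r^{-3/2+i\beta})$, and it has to be continued by an even Jacobi field on $N_e$.

\begin{dfn}
Let $\cP$ be the set of $(e,t)$, with $t$ small, such that
$$-\beta\log t\equiv\phi(e)\pmod\pi\quad\text{and}\quad D(e)>t^{1/50}.$$
Let $\cP_0$ be the set of $(e,t)$ with $e$ on the axis and $-\beta\log t\equiv\phi_0(e)$ modulo $\pi$. On both sets $t$ is locally a function of $e$. Let $u_{e,t}$ be the real multiple of $u_e$, or of $U$ in the case of $\cP_0$, with $z(u_{e,t})=t^{-i\beta}$.

The \emph{graph} of a normal field $v$ consists of the points $(p+v)/|p+v|$. We define a compact nonsingular 5-fold $\tilde N(e,t)\subset\Sp$ in three parts.
\begin{itemize}
\item[(a)] For $r\leq t^{1/2}$ it is the radial projection of $\iota_e(tA\times\{\pm1\})$. Away from a core of size $O(t)$, this is the graph over $N_e$ of $u=t\cos r\;a(t^{-1}\tan r)\,e$.
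\item[(b)] For $r\geq2t^{1/2}$ it is the graph of $u=\kappa u_{e,t}$.
\item[(c)] In between, we interpolate these two functions using a fixed cut-off function of $r/t^{1/2}$.
\end{itemize}
Its \emph{radius function} is $\rho=(1-x_0^2)^{1/2}$, which satisfies $\rho\geq t/C_0$.
\end{dfn}

For a family of submanifolds indexed by $\cP$ or $\cP_0$, let $T_\eta$ be the normal velocity in the direction $\eta$. Let $\partial$ denote covariant differentiation in $e$ along normal trajectories. We write $v=\cO(t^a\rho^{a'})$ if
$$|\nabla^i\partial^lv|\leq C_{il}\,t^{a-l/10}\rho^{a'-i}\quad\text{for all $i,l\geq0$}.$$
Since $|\partial^l\log t|\leq CD^{-l}$ for $l\geq1$ and $|\partial^lu_{e,t}|\leq CD^{-1-l}r^{-3/2}$, we have
\begin{equation}\label{TZ}
T_\eta=Z_\eta^\perp+\cO(t^{-1/10}\kappa\rho^{-3/2})\quad\text{for $|\eta|=1$}.
\end{equation}

\begin{lemma}\label{error}
On $\tilde N(e,t)$, $H_W=\cO(t^{9/10}\kappa\rho^{-7/2})$.
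\end{lemma}

\begin{proof}
We measure each error relative to $\kappa\rho^{-7/2}$. In (a), the metric and the weight are Euclidean up to $O(\rho^2)$, and the cone itself has $H_W=0$. So the error is $O(\rho^2)=O(t)$. In (b) only quadratic terms occur, and they give $O(D^{-2}\kappa\rho^{-5/2})=O(D^{-2}t^{5/4})$. In (c) the two functions have the same leading term, and the remainders contribute a further $O(D^{-1}t+t^{5/4})$. Derivatives are estimated in the same way.
\end{proof}

\subsection{Estimates which are uniform in {\boldmath $t$}}

Let $\mathcal{A}_l=\{2^{-l-1}\leq\rho\leq2^{-l}\}$ and define
$$\|v\|_\cX=\sup_l\sum_{i=0}^2\|\rho^{i-1}\nabla^iv\|_{L^2(\mathcal{A}_l)},\qquad\|g\|_\cY=\sum_l\|\rho g\|_{L^2(\mathcal{A}_l)}.$$
The first norm corresponds to the growth rate $\rho^{-3/2}$. We have $\|v\|\leq C_0\|v\|_\cX$, $\|g\|_\cY\leq C_0\|g\|$ and $|\la v,g\ra_{L^2}|\leq\|v\|_\cX\|g\|_\cY$. Outside the core we use the components $(u,u^\circ)$ of $v$, obtained by projection to $\nu(N_e)$.

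\begin{prop}\label{uniform}
Normal fields on $\tilde N(e,t)$ satisfy the following estimates.
\begin{itemize}
\item[\emph{(a)}] $\|v\|_\cX\leq C_0\big(\|Jv\|_\cY+|v(\frac\pi2)|\big)$, and hence $\|v\|_\cX\leq C_0(\|Jv\|_\cY+\|v\|)$.
\item[\emph{(b)}] On $\cP$, $\|v\|_\cX\leq C_0D^{-1}\big(\|Jv\|_\cY+|u^\circ(\frac\pi2)|\big)$.
\item[\emph{(c)}] On $\cP_0$ and over the wedge, $\|v\|_\cX\leq C_0\big(\|Jv\|_\cY+|u^\circ(\frac\pi2)|+|u(\frac\pi2)\cdot e_\delta|\big)$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Fix $r_0$ small and $R$ large. On $\{r\geq r_0\}$ we solve an ordinary differential equation starting from $r=\frac\pi2$, where $\nabla_rv=0$. On the neck $Rt\leq r\leq r_0$, put $y=r^{3/2}v$ and $\tau=\log r$. Then
$$y_{\tau\tau}-\textstyle\frac14\,{\rm diag}(-7,25,25,25,25)\,y=r^{7/2}Jv+O\big(r^2+(t/r)^{5/2}+t\big)(|y|+|y_\tau|).$$
The coefficient in the last term has small integral in $\tau$, and $\int r^{7/2}|Jv|\,d\tau\leq C_0\|Jv\|_\cY$. Integrate the oscillating modes and the modes $e^{5\tau/2}$ inwards from $r_0$, and the modes $e^{-5\tau/2}$ outwards from $Rt$. This bounds $\sup(|y|+|y_\tau|)$ on the neck by a multiple of $\|Jv\|_\cY+|v(\frac\pi2)|+E$. Here $E$ is the size of the Cauchy data of the last four components of $y$ at $r=Rt$.

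Suppose (a) fails along a sequence with $t\rightarrow0$, $\|v\|_\cX=1$ and right-hand side tending to zero. On the core, $t^{3/2}v$ subconverges after rescaling to a Jacobi field on $A\subset\R^6\subset\R^{18}$ which is $O(r^{-3/2})$. Its components normal to $\R^6$ are decaying harmonic functions, so they vanish. Thus $E\rightarrow0$, and $y\rightarrow0$ uniformly on the neck. The limit therefore vanishes for $r\geq R$, and so everywhere. Elliptic estimates on the $\mathcal{A}_l$ now give $\|v\|_\cX\rightarrow0$, a contradiction. The second inequality follows from an interior estimate near $r=\frac\pi2$.

(b) Dilation gives a Jacobi field on $tA$ with leading term $\Re(\omega_tr^{-3/2+i\beta})$, where $\omega_t=(\frac52-i\beta)t^{-i\beta}$. Let $\psi\in\mathcal{V}_e$ have unit size, with $z(\psi)\in\R\omega_t$. Interpolate at $r\sim t^{1/2}$ between $\psi$ and the matching multiple of this Jacobi field. We obtain $\tilde\psi$ on the half $\{x_0\geq0\}$, and $\|J\tilde\psi\|_\cY\leq t^{1/2}$ by the calculation in Lemma \ref{error}. Green's formula gives
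\begin{equation}\label{test}
\big|u(\textstyle\frac\pi2)\cdot\psi'(\frac\pi2)\big|\leq C_0\big(\|Jv\|_\cY+t^{1/2}\|v\|_\cX\big).
\end{equation}
Consider the map $\psi\mapsto\big(\psi'(\frac\pi2),\Im(\bar\omega_tz(\psi))\big)$ from $\mathcal{V}_e$ to $\R^4$. In a basis containing $U$ and $\Xi$ it is block triangular. Its determinant has size comparable to $|\Im(\bar\omega_tz(u_e))|=\beta|z(u_e)|$, and hence to $D$. So \eq{test} bounds $u(\frac\pi2)$ with the loss of a factor $D^{-1}$. Now use (a), noting that $t^{1/2}D^{-1}$ is small.

(c) In these cases $|\Im(\bar\omega_tz(U))|\geq1/C_0$. So we can prescribe the $e$ and $e_\theta$ components of $\psi'(\frac\pi2)$, with $\psi$ bounded and $z(\psi)\in\R\omega_t$. Use \eq{test} and (a) again.
\end{proof}

\begin{remark}[Note]
Passing to the graph of a field which is $\cO(t^{4/5}\kappa\rho^{-3/2})$ changes $J:\cX\rightarrow\cY$ by $O(t^{4/5})$. So Proposition \ref{uniform} holds on such a graph too, as does \eq{TZ}.
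\end{remark}

\section{Desingularization: stage 2}\label{s5}

\subsection{The motion of the cross-section}

We look for solutions whose cross-sections move according to an equation $m\,de/ds=Y(e)$. Then $V=T_Y/m$, and
$$\mathcal{M}=H_W+T_Y+(m^2+|T_Y|^2)^{-1}\partial_YT_Y.$$

\begin{prop}\label{formal}
Let $n\geq20$. On $\cP$ and $\cP_0$ there are a vector field $Y$ and normal fields $v=\cO(t^{4/5}\kappa\rho^{-3/2})$ such that the graphs $N'(e,t)$ of $v$ satisfy $\mathcal{M}=\cO(t^n)$. They are $\varsigma$-equivariant and agree on $\cP\cap\cP_0$. For a fixed constant $c_0>0$,
\begin{equation}\label{Yeq}
Y=c_0\kappa^2\nabla\phi+\cO(t^{1/2}\kappa^2),
\end{equation}
with $\phi_0$ in place of $\phi$ on $\cP_0$. At $e=b$ both $Y$ and $\mathcal{M}$ vanish, and $N'(b,t)$ is an embedded minimal hypersurface of $\Sp_b$ which does not depend on $m$.
\end{prop}

\begin{proof}
Write $\mathcal{M}=\Psi+\mathcal{K}$, where $\Psi(v,Y)=H_W+Z_Y^\perp$ is evaluated on the graph of $v$. We impose $u^\circ(\frac\pi2)=0$, and on $\cP_0$ we use only $\varsigma$-invariant fields. Say that $(v,Y)$ has \emph{size} $a$ if $v=\cO(a\rho^{-3/2})$ and $Y=\cO(a)$. Say that a right-hand side has size $a$ if it is $\cO(a\rho^{-7/2})$.

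Consider the equation $Jv+Z_Y^\perp=g$ on $\tilde N(e,t)$. By \eq{killing} and Lemma \ref{error}, $\|JZ_\eta^\perp\|_\cY\leq t^2|\eta|$. Pairing with $Z_Y^\perp$ therefore gives $|Y|\leq C_0(\|g\|_\cY+t^2\|v\|_\cX)$. Proposition \ref{uniform} then gives $\|v\|_\cX+|Y|\leq C_0t^{-1/50}\|g\|_\cY$. The problem has index zero, so it is uniquely solvable. By Schauder estimates on the $\mathcal{A}_l$, the inverse has norm at most $Ct^{-1/50}|\log t|$ between H\"older spaces with weights $\rho^{-7/2}$ and $\rho^{-3/2}$.

On pairs of size $t^{4/5}\kappa$ we have $|v|/\rho\leq Ct^{4/5}$, so the remaining terms of $\Psi$ have Lipschitz constant $O(t^{4/5})$. By Lemma \ref{error} and the Contraction Mapping Theorem, $\Psi(v,Y)=g$ has a unique solution of size $t^{4/5}\kappa$ whenever $g$ has size $t^{9/10}\kappa$. The bounds on $e$-derivatives follow by differentiating the equation. Each derivative costs a factor $D^{-1}$ and one further inversion, which together are less than $t^{-1/10}$. In the same way, changing $g$ by a term of size $a$ changes the solution by a term of size $t^{-1/10}a$.

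By \eq{TZ}, $\mathcal{K}$ has size $t^{3/5}\kappa^2$ on such pairs. Changing the pair by a term of size $a$ changes $\mathcal{K}$ by a term of size $t^2a$. Define
$$\Psi(v_0,Y_0)=0,\qquad\Psi(v_{l+1},Y_{l+1})=-\mathcal{K}(v_l,Y_l).$$
Each step improves $\mathcal{M}$ by at least a factor $t$, and we stop after finitely many steps. Uniqueness gives the equivariance and the agreement on $\cP\cap\cP_0$.

To find $Y$, integrate $\la\mathcal{M},Z_\eta\ra$ and use \eq{killing}:
$$\int\la Z_Y^\perp,Z_\eta^\perp\ra=\int Z_\eta f+\cO(t^{1/2}\kappa^2).$$
The derivative of $\ell_B$ along $Z_\eta$ is another form $\ell_{B'}$. So $Z_\eta f$ is at least quadratic in forms which vanish on $N_e$. At the point with normal coordinate $u$, its quadratic part is $-\frac12\sin^2r\;u\cdot\dot\Gamma u$, where the frame is moved by $Z_\eta$. Cancelling a common constant, we get
$$\la Y,\eta\ra\lla1,1\rra=-\textstyle\frac12\kappa^2\lla u_{e,t},\dot\Gamma u_{e,t}\rra+\cO(t^{1/2}\kappa^2).$$
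By \eq{green} the first term on the right is $\frac12\beta\kappa^2d\phi(\eta)$. This proves \eq{Yeq}.

Finally, $\ell_{B_1}$ and $\ell_{B_2}$ vanish on $\Sp_b$, so $f$ and $df$ do too. Also $\tilde N(b,t)$ is embedded in $\Sp_b$. So at $e=b$ the contraction preserves the pairs with $Y=0$ and $v$ tangent to $\Sp_b$. Hence $Y_0(b)=0$. Since $\mathcal{K}$ vanishes wherever $Y$ does, all the iterates agree at $b$.
\end{proof}

\begin{dfn}
For large $k$ define $t_k$ by $-\beta\log t_k=\phi_0(b)+k\pi$, and let $\Sigma_k=N'(b,t_k)$.
\end{dfn}

Let $e$ lie in a compact set not containing $e_*$, and let $|\eta|=1$. Differentiating $\mathcal{M}=\cO(t^n)$ in the direction $\eta$ and using \eq{TZ} gives
\begin{equation}\label{JT}
\big\|JT_\eta+Z^\perp_{\nabla_\eta Y}\big\|\leq C_0|Y|+o(t^5).
\end{equation}
By Proposition \ref{uniform}(b), $\|v\|\leq C\|Jv\|$ on a subspace of codimension two. So $J$ has exactly two eigenvalues in an interval $(-1/C,1/C)$. They are $O(t^5)$, and the sum of their eigenspaces is within $O(t^5)$ of the span of the $T_\eta$. Taking $e=b$ and using Lemma \ref{loop}, we see that \emph{$J$ is invertible on $\Sigma_k$}.

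\subsection{Constructing {\boldmath $\tilde M_k$}}\label{s5path}

Given $n$, we take $c$ so small that \eq{wedge} forces $d\log\delta/d\log|\epsilon|>2K$ along the flow in the wedge, where $K=100n$. This is possible because the left-hand side is at least $1/(C_0c)$.

By \eq{Yeq} and Lemma \ref{loop}, for large $k$ there is a trajectory of $Y/m$ which leaves $(b,t_k)$ at $s=-\infty$ and enters the wedge. The $\delta$ component of the error in \eq{Yeq} is odd in $\delta$, so $Y/\kappa^2$ also satisfies inequalities of the form \eq{wedge}. In the wedge the trajectory is therefore a graph $\delta(\epsilon)$ with $|\delta|\leq C|\epsilon|^K$. Differentiating its equation gives
\begin{equation}\label{flat}
|d^l\delta/d\epsilon^l|\leq C|\epsilon|^{K-l}\quad\text{for $l\leq3$}.
\end{equation}
Cut $\delta(\epsilon)$ off to zero between $\epsilon=-2t_k^{1/100}$ and $\epsilon=-t_k^{1/100}$, keeping the $\epsilon$ component of the equation $m\,de/ds=Y$. This takes place inside $\cP$, preserves \eq{flat}, and introduces an error $O(t_k^n)$. Then follow $Y/m$ in $\cP_0$. By Proposition \ref{phase} the path passes through $e_*$ and converges to $b$ as $s\rightarrow\infty$. On this last part $-\beta\log t=\phi_0+(k+1)\pi$, so $t\rightarrow t_{k+1}$.

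\begin{dfn}
Let $\tilde M_k=\bigcup_s\{s\}\times N'(e(s),t(s))$. Its two ends are asymptotic to the cylinders on $\Sigma_k$ and $\Sigma_{k+1}$. Since $t(s)$ is comparable to $t_k$, we now write $t$ for $t_k$ in estimates. We write $\nu=|de/ds|$.

Using \eq{flat}, fix $\epsilon_1>0$ independent of $k$ such that, for $-5\epsilon_1\leq\epsilon<0$, the returning path lies in the wedge and $|d^l\delta/d\epsilon^l|\leq\epsilon^4$ for $l\leq3$. For $i=1,\ldots,5$ let $s_i$ be the time at which it passes $\epsilon=(i-6)\epsilon_1$. Put $I_1=(-\infty,s_5]$ and $I_2=[s_1,\infty)$.
\end{dfn}

We record four consequences of the construction. The natural unit of time is $mt^{-5}$.
\begin{itemize}
\item[(i)] The speed satisfies $\nu\leq Ct^5/m$. Outside an interval of length $Cmt^{-5}$ containing the $s_i$, it decays towards both ends at an exponential rate of at least $t^5/(Cm)$. On that interval $\nu\geq t^5/(Cm)$.
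\item[(ii)] $|\nabla^i\nabla_s^lV|\leq C\nu\rho^{1-i}(t^4/m)^l$, and $|\nabla^iH_W|\leq Ct^5\rho^{1-i}$.
\item[(iii)] $|\nabla^i\nabla_s^l\mathcal{M}|\leq Ct^{n-8}\nu\rho^{-i}$. At the ends this uses $\mathcal{M}=0$ at $b$.
\item[(iv)] On $I_2$ we have $\nu\leq C_0ct^5/m$ and $|d\nu/ds|\leq C_0\nu t^5/m$. The curvature of the path, and the derivatives of $\log t$ and $r^{3/2}u_{e,t}$ along it, are bounded by $C_0$. So for $Z=Z_{de/ds}$, both $V-Z^\perp$ and $Z^\top$ are bounded by $C_0\nu\kappa\rho^{-3/2}$, with corresponding bounds on their spatial derivatives.
\end{itemize}

\section{The linearised operator}\label{s6}

Parallel transport by $\nabla_s$, corrected by the square root of the Jacobian, identifies the $L^2$ spaces of the cross-sections of $\tilde M_k$ isometrically. In this section a dot denotes the $s$-derivative in this trivialisation. By Lemma \ref{slices} and (ii),
\begin{equation}\label{model}
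\cL^*\sigma=\ddot\sigma-m\dot\sigma+J\sigma+O(t^9/m)\big(|\sigma|+|\nabla\sigma|+|\nabla^2\sigma|\big).
\end{equation}
Differentiating \eq{Meq} and using (ii) and (iii) gives
\begin{equation}\label{LV}
\|\ddot V+m\dot V+JV\|\leq t^7\nu.
\end{equation}
Put $\bar V=V/\nu$. Its norm is comparable to 1. By \eq{LV} and \eq{TZ} we have $\|J\bar V\|\leq Ct^5$, and on $I_2$ we may take $C=C_0$ by (iv).

\subsection{The small eigenvalues}

On $I_1$ let $P=P_1$ be the spectral projection for the two small eigenvalues of $J$ found after \eq{JT}.

On $I_2$, Proposition \ref{uniform}(c) allows at most three eigenvalues in $(-1/C_0,1/C_0)$. Let $\tilde\xi$ be the field $u=\xi e_\delta$, cut off at $r\sim t^{1/2}$. Then $\tilde\xi$, $Z^\perp_{e_\theta}$ and $Z^\perp_{e_\delta}$ are almost orthogonal, and their images under $J$ have norm at most $C_0c$. So there are exactly three such eigenvalues, each of size at most $C_0c$. Let $P=P_2$ be their spectral projection.

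In both cases let $P'$ be the projection onto the orthogonal complement of $PV$ in the range of $P$. Let $h=P'JP'$, acting on the range of $P'$. This range has dimension one on $I_1$ and two on $I_2$.

\begin{prop}\label{spec}
The first two derivatives of $\bar V$, $P$ and $P'$ have norm at most $Ct^4/m$. Moreover:
\begin{itemize}
\item[\emph{(a)}] on $I_1$ we have $|h|\leq Ct^5$, and $h\geq t^5/C$ for $s\in[s_1,s_5]$ and for $s\leq s_1-Cmt^{-5}$;
\item[\emph{(b)}] on $I_2$ we have $\|h\|\leq C_0c$, $\det h\leq-t^5/C_0$ and $\|\dot h\|\leq C_0ct^5/m$.
\end{itemize}
\end{prop}

\begin{proof}
Both $P$ and $JP$ are contour integrals of the resolvent $R$ of $J$, over a circle at a definite distance from the spectrum. By Proposition \ref{uniform}(a) and duality, $R$ is bounded from $\cY$ to $\cX$. By (ii), $\dot J$ and $\ddot J$ have norm at most $Ct^5|\log t|/m$ from $\cX$ to $\cY$. Together with (ii) this gives the first statement.

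(a) Let $\eta$ be the unit normal to the path. By \eq{JT},
$$|h+\la\nabla_\eta Y,\eta\ra|\leq C_0|Y|+o(t^5).$$
As $s\rightarrow-\infty$, $Y$ tends to zero and $\eta$ becomes tangent to the axis, along which the Hessian of $\phi$ is $-\gamma$. On $[s_1,s_5]$ we have $|Y|\leq C_0ct^5$, and the Hessian in the direction $\eta$ is $2/q+O(1)$, where $q$ is small and negative. Now use \eq{Yeq}.

(b) We first remove the logarithm from the bound on $\dot R$. Fix $s$, and view the cross-sections in a frame rotating with $Z=Z_{de/ds}$. In this frame their velocity is $V-Z$, and $f$ has derivative $Zf$. By (iv), the coefficients of $J$ change at the scale-invariant rate $C_0\nu\big((t/\rho)^{5/2}+\rho\big)$. This is summable over the $\mathcal{A}_l$, so the derivative of $J$ has norm at most $C_0\nu$ from $\cX$ to $\cY$.

Returning to our trivialisation adds to $\dot R$ a commutator with a bundle map of norm at most $C_0\nu$. Thus $\|\dot R\|\leq C_0\nu$. The derivative of $\bar V$ obeys the same bound, by \eq{TZ} and (iv). Hence $\|\dot h\|\leq C_0\nu\leq C_0ct^5/m$.

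Now let $Z=Z_{e_\delta}$. Recall that $Zf$ is at least quadratic in forms $\ell_B$, and so is $ZZf$. These forms are $O(\kappa\rho^{-1/2})$ on the cross-section. From \eq{killing} and \eq{coupling} we obtain
$$\|JZ^\perp\|\leq C_0\kappa,\qquad|\la JZ^\perp,Z^\perp\ra|\leq C_0\kappa^2,\qquad|\la JZ^\perp,\tilde\xi\ra|\geq\kappa/C_0.$$
For the last of these, note that the leading term of $JZ^\perp$ is $\kappa\sin^2r\,(\partial_\delta\Gamma)u_{e,t}$, and that $u_{e,t}=\pm we+O(cr^{-3/2})$.

We also have $\|(1-P)Z^\perp\|\leq C_0\kappa$, $\|J\bar V\|\leq C_0\kappa^2$ and $\|\tilde\xi-P'\tilde\xi\|\leq C_0c$, and $Z^\perp$ is almost orthogonal to $\bar V$. So in an orthonormal basis whose first vector is proportional to $P'Z^\perp$,
$$|h_{11}|\leq C_0\kappa^2,\qquad|h_{12}|\geq\kappa/C_0,\qquad|h_{22}|\leq C_0c.$$
For small $c$ this gives the bound on $\det h$.
\end{proof}

\begin{remark}
Part (b) is what allows the path to cross the resonance. The eigenvalue belonging to $\xi e_\delta$ on $N_e$ changes sign at $e_*$, but after gluing, $h$ remains invertible.
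\end{remark}

\subsection{The main estimate}

\begin{thm}\label{adjoint}
If $k$ is large and $m\leq t_k^{-2}$, every compactly supported normal field $\sigma$ on $\tilde M_k$ satisfies $\|\sigma\|\leq t_k^{-7}\|\cL^*\sigma\|$.
\end{thm}

\begin{proof}
Suppose that $\|\sigma\|=1$ and $\|\cL^*\sigma\|\leq t^7$. We shall show that $\|\sigma\|=o(1)$, a contradiction. Norms now include integration in $s$. All cut-off functions $\chi(s)$ vary on the time scale $mt^{-5}$.

The potential in $\cL^*$ is $O(t^{-2})$. Integration by parts gives $\|\nabla\sigma\|\leq Ct^{-1}$, and elliptic estimates then give $\|\nabla^2\sigma\|\leq Cmt^{-2}$. By \eq{model},
\begin{equation}\label{start}
\|\ddot\sigma-m\dot\sigma+J\sigma\|\leq Ct^7.
\end{equation}

\emph{Step 1: the large eigenvalues.} On either interval $I_i$, the spectrum of $J+P$ avoids $(-1/C,1/C)$ and is bounded above by $Ct^{-2}$. If $J+P$ is frozen at one time, the Fourier transform in $s$ gives
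$$\|v\|+m\|\dot v\|+t^2\|Jv\|\leq C\|\ddot v-m\dot v+(J+P)v\|.$$
Over a time $Tm$, (ii) shows that $(J+P)v$ differs from its frozen version by at most $CT(t^5\|Jv\|+t^3\|v\|)$. Take a partition of unity on this time scale, with $T$ large and fixed. We deduce the same estimate, without freezing, for all $v$ supported in $I_i$.

Apply it to $v=\chi(1-P)\sigma$. The commutators are at most $C(t^4/m)(m\|\sigma\|+\|\dot\sigma\|)\leq Ct^3$. So $(1-P)\sigma$ and its derivative are $O(t^3)$ in $L^2$. This holds on $(-\infty,s_4]$ for $P_1$ and on $[s_2,\infty)$ for $P_2$.

\emph{Step 2: the direction of motion.} Put $\mathcal{F}(s)=\la\dot\sigma,V\ra-\la\sigma,\dot V\ra-m\la\sigma,V\ra$. Then
$$\dot{\mathcal{F}}=\la\ddot\sigma-m\dot\sigma+J\sigma,V\ra-\la\sigma,\ddot V+m\dot V+JV\ra,$$
so $\|\dot{\mathcal{F}}/\nu\|\leq Ct^7$ by \eq{LV} and \eq{start}. Integrate from $-\infty$ on $(-\infty,s_1]$, and from $+\infty$ on $[s_1,\infty)$. By (i) and Young's inequality, $\|\mathcal{F}/\nu\|\leq Cmt^2$.

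The function $a=\la\sigma,\bar V\ra$ satisfies $\|\dot a-ma-\mathcal{F}/\nu\|\leq Ct^4$. Hence $\|a\|+\|\dot a\|/m\leq Ct^2$.

Put $y=P'\sigma$. On the two intervals of Step 1 we now have
\begin{equation}\label{rest}
\|\sigma-y\|+m^{-1}\|\dot\sigma-\dot y\|\leq Ct^2.
\end{equation}
Apply $P'$ to \eq{start}, and use \eq{rest}, Proposition \ref{spec} and $\|J\bar V\|\leq Ct^5$. In a parallel frame for the range of $P'$ we find
\begin{equation}\label{ode}
\|\ddot y-m\dot y+hy\|\leq Ct^6.
\end{equation}

\emph{Step 3: the interval $I_2$.} By Proposition \ref{spec}(b), $h$ has eigenvalues $\lambda_+>0>\lambda_-$ with $|\lambda_+\lambda_-|\geq t^5/C_0$ and $|\lambda_\pm|\geq t^5/(C_0c)$. Write $y=y_++y_-$ accordingly, and let $S={\rm sign}(h)$. Then $\dot S$ exchanges the two eigenspaces, and
$$m\|\dot S\|\leq2m\|\dot h\|/(\lambda_+-\lambda_-)\leq C_0ct^{5/2}.$$
Therefore $m|\la\dot Sv,v\ra|\leq C_0c\la|h|v,v\ra$ for all $v$.

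We claim that $y_-$ is $O(t^2)$ in $L^2[s_2,s_3]$. On this interval the range of $P_2'$ contains that of $P_1'$. The orthogonal complement is within $O(t^5)$ of the range of $P_2-P_1$, where $J$ has an eigenvalue of size at least $1/C$. In this splitting $h$ is diagonal up to $O(t^{10})$. Its small eigenvalue is positive, by Proposition \ref{spec}(a), so the large one is $\lambda_-$. Step 1 for $P_1$ now proves the claim.

Let $\chi$ increase from 0 to 1 on $[s_2,s_3]$, and put $v=\chi y$. Then
$$\ddot v-m\dot v+hv=g,\qquad g=-m\dot\chi y+2\dot\chi\dot y+O_{L^2}(t^6),$$
and $\|g\|\leq Ct^4$. Pairing with $\dot v$ and integrating gives
$$\|\dot v\|^2\leq C_0ct^5\|v\|^2+Ct^8.$$
Pairing with $Sv$ gives
$$\int\la|h|v,v\ra=\int\Big(\la g,Sv\ra+\la\dot v,S\dot v\ra+\la\dot v,\dot Sv\ra-\textstyle\frac m2\la\dot Sv,v\ra\Big).$$
For small $c$, the last three terms are absorbed by the left-hand side, up to $O(t^6)$. Using $\chi\dot y=\dot v-\dot\chi y$ and the claim,
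$$\int\la g,Sv\ra\leq m\int\chi\dot\chi\,\big(|y_-|^2-|y_+|^2\big)+Ct^6\leq Ct^6.$$
Thus $\|v\|\leq Ct^{1/2}$ and $\|\dot v\|\leq Ct^2$. With \eq{rest}, this shows that $\sigma$ and $\dot\sigma/m$ are $O(t^{1/2})$ in $L^2[s_3,\infty)$.

\emph{Step 4: the interval $I_1$.} Now let $\chi$ decrease from 1 to 0 on $[s_3,s_4]$, and put $v=\chi P_1'\sigma$, a scalar function. By \eq{ode} and Step 3,
$$\|\ddot v-m\dot v+hv\|\leq Ct^{11/2}.$$
In particular $\|\dot v\|\leq Ct^5$. By Proposition \ref{spec}(a) there is a function $\psi(s)$ with $|\psi|\leq C$, $0\leq\dot\psi\leq Ct^5/m$ and $h+\frac m2\dot\psi\geq t^5/C$. Pairing with $e^\psi v$ gives
$$\int e^\psi\big(h+\textstyle\frac m2\dot\psi\big)v^2\leq Ct^{11/2}.$$
So $\|v\|\leq Ct^{1/4}$. Together with \eq{rest} and Step 3 this gives $\|\sigma\|=o(1)$.
\end{proof}

\section{Desingularization: final stage}\label{s7}

\begin{dfn}
A solution is \emph{regular} if two conditions hold. First, outside a compact set it consists of one or two graphs over half-cylinders on some of the $\Sigma_k$, of fields with all derivatives in $L^2$. Second, $\|\sigma\|\leq{\rm const}\cdot\|\cL^*\sigma\|$ for all compactly supported normal fields $\sigma$.
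\end{dfn}

By duality, the second condition says that $\cL$ has a bounded right inverse on $L^2$. By elliptic regularity this inverse maps $L^2_4$ to $L^2_6$. In six dimensions $L^2_4$ is an algebra and $L^2_6\subset C^2$.

\subsection{One circuit}

\begin{prop}\label{circuit}
Suppose that $n$ is large and $c$ is small. For all large $k$ and all $m\leq t_k^{-2}$ there is a regular solution $M_k$, running from $\Sigma_k$ to $\Sigma_{k+1}$. It is the graph over $\tilde M_k$ of a field with $C^2$ norm at most $t_k^3$.
\end{prop}

\begin{proof}
The 6-fold $\tilde M_k$ and the coefficients of the equation have bounded geometry at the scale $t^2$. So there is an exponent $n_0$, independent of $n$ and $c$, for which the following statements hold when $t$ is small.
\begin{itemize}
\item By Theorem \ref{adjoint}, $\cL$ has a right inverse $L^2_4\rightarrow L^2_6$ of norm at most $t^{-n_0}$.
\item By (i) and (iii), the weighted mean curvature of $\tilde M_k$ has $L^2_4$ norm at most $t^{n-n_0}$.
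\item On the ball of radius $t^{n_0}$ in $L^2_6$, the nonlinear part $\mathcal{Q}$ of the equation for a graph satisfies
$$\|\mathcal{Q}(v)-\mathcal{Q}(v')\|_{L^2_4}\leq t^{-n_0}\big(\|v\|_{L^2_6}+\|v'\|_{L^2_6}\big)\|v-v'\|_{L^2_6}.$$
\end{itemize}
Fix $n$ much larger than $n_0$, and then fix $c$. The Contraction Mapping Theorem gives a solution with $\|v\|_{L^2_6}\leq2t^{n-2n_0}$. By elliptic regularity it is smooth, with all derivatives in $L^2$. The resulting change in $\cL$ is too small to destroy the right inverse, so $M_k$ is regular.
\end{proof}

\subsection{The cap}

We now use the freedom to take $m$ large. The next result is modelled on the smoothing theorem of Hardt and Simon \cite{HS}, and its proof uses Ilmanen's translating graphs \cite{Ilmanen}. We quote two facts.
\begin{itemize}
\item In a Riemannian 7-manifold, smooth embedded stable minimal hypersurfaces with locally bounded area subconverge smoothly, possibly with multiplicity, away from their boundaries \cite{SS}.
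\item Any two compact minimal hypersurfaces of a round sphere intersect \cite{Frankel}.
\end{itemize}

\begin{prop}\label{cap}
If $k$ is large and $m\geq t_k^{-3/2}$, there is a connected regular solution in $\{s\geq0\}$ with a single end, asymptotic to the cylinder on $\Sigma_k$.
\end{prop}

\begin{proof}
Write $\Sigma=\Sigma_k$ and $t=t_k$. We work in $\R\times\Sp_b$, where $f$ and $df$ vanish. Let $\Omega$ be a component of $\Sp_b\setminus\Sigma$. It is $G$-invariant, because $G$ is generated by reflections with fixed points off $\Sigma$.

Let $\tau$ be the distance to $\Sigma$ on $\Omega$. By Laplacian comparison, $\Delta\tau\leq-5\tan\tau$ in the barrier sense. By the construction of $\Sigma$, the function $\tau$ is smooth on $\{\tau<t/C\}$, and $|\Delta\tau|\leq Ct^{-2}\tau$ there. A graph $\{s=u\}$ is a solution when
$$\mathcal{T}u:=\Delta u-(1+|\nabla u|^2)^{-1}\nabla^2u(\nabla u,\nabla u)=m.$$
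On a solution put $\Delta_m=\Delta+m\nabla_{\nabla s}$, and let $\zeta$ be the normal component of $\partial_s$. Then
\begin{equation}\label{capeq}
\Delta s=m\zeta^2,\qquad\Delta_ms=m,\qquad\Delta_m\zeta+\Lambda\zeta=0.
\end{equation}
Here $\Lambda\geq0$ is the squared norm of the second fundamental form plus the normal Ricci curvature.

\emph{Existence.} For small $\alpha>0$ we solve $\mathcal{T}u=m$ on $\{\tau>\alpha\}$ with zero boundary values. The functions $0$ and $-a(\tau-\alpha)$, with $5a\tan\alpha>m$, are barriers. By \eq{capeq}, $\zeta=(1+|\nabla u|^2)^{-1/2}$ attains its minimum on the boundary. These $C^1$ bounds also hold when $m$ is decreased, so the continuity method gives a solution $u_\alpha$. It is unique, hence $G$-invariant.

Add a constant so that $\min u_\alpha=0$, and let $T_\alpha$ be the new boundary value. Let $\bar u=t\vartheta(\tau/t)$, where $\vartheta(x)=-\log x$ near $0$ and $\vartheta$ is constant for $x\geq1/(2C)$. Then $\mathcal{T}\bar u\leq C/t<m$. So $u_\alpha-\bar u$ has no interior maximum, and comparing at a fixed interior point gives $T_\alpha\rightarrow\infty$ as $\alpha\rightarrow0$.

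By the first equation in \eq{capeq}, the flux $\int_{\{s=T\}}|\nabla s|$ increases with $T$. It is at most ${\rm vol}\{\tau=\alpha\}\leq{\rm vol}(\Sigma)$. Since $|\nabla s|^2+\zeta^2=1$, we get
\begin{equation}\label{area}
\int\zeta^2\leq m^{-1}{\rm vol}(\Sigma),\qquad{\rm vol}\{T\leq s\leq T'\}\leq(T'-T+m^{-1})\,{\rm vol}(\Sigma).
\end{equation}
The graphs are minimal for the conformal metric $e^{ms/3}(ds^2+g_{\Sp_b})$, and they are stable because $\zeta>0$. So they subconverge smoothly. Let $M$ be a component of the limit which meets $\{s=0\}$. There $\zeta=1$, so $\zeta>0$ on $M$ by the maximum principle. Also $s$ is unbounded on $M$, since $\Delta_ms=m$.

By \eq{area}, any limit of translates of the end of $M$ is a cylinder on a compact minimal hypersurface in $\bar\Omega$. Each component of this hypersurface meets $\Sigma$, so it equals $\Sigma$ by the maximum principle. The multiplicity is one, again by \eq{area}. Thus $M$ has one end, which converges smoothly to $\R\times\Sigma$.

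As $J$ is invertible on $\Sigma$, the operator $\partial_s^2+m\partial_s+J$ has no imaginary indicial roots. So the convergence is exponential and $\cL^*$ is Fredholm.

\emph{Regularity.} It remains to show that $\cL^*\sigma=0$ and $\sigma\in L^2_2$ imply $\sigma=0$. Put $v=e^{-ms}\sigma$. This is a Jacobi field, and $v$ and $\nabla v$ are square integrable against $e^{ms}$. The components of $v$ tangent and normal to $\R\times\Sp_b$ decouple.

On the normal component the potential of $\cL$ is bounded by $C_0$. But $\Delta_ms=m$ and $|\nabla s|\leq1$ give the Hardy inequality
$$\int|\nabla v|^2e^{ms}\geq\frac{m^2}4\int|v|^2e^{ms}.$$
So this component vanishes.

For the tangential component, integration by parts gives $\int\zeta^2|\nabla(v/\zeta)|^2e^{ms}=0$. Hence $v$ is a multiple of $\zeta$. If the multiple were nonzero, then $e^{ms}\nabla\zeta$ would lie in $L^2$. Integrating the last equation in \eq{capeq} would give $\int\Lambda\zeta e^{ms}=0$, which is false.
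\end{proof}

\subsection{Joining the circuits}

We use the usual gluing of transverse trajectories in Floer theory; compare \cite[Chapter 4]{Donaldson}. No uniformity in $k$ is needed here.

\begin{lemma}\label{join}
Let $M'$ and $M''$ be regular solutions. Suppose that the positive end of $M'$ and the negative end of $M''$ are asymptotic to the same cylinder. Translate $M''$ by $4T$, and interpolate between the two ends near $s=2T$. For large $T$ there is a regular solution which is a graph over the resulting 6-fold, and its $L^2_6$ norm tends to zero as $T\rightarrow\infty$.
\end{lemma}

\begin{proof}
The error of the interpolation tends to zero in $L^2_4$. Take functions of $s$ with $\chi_1^2+\chi_2^2=1$, which vary only on $[T,3T]$ and have derivatives $O(1/T)$. Apply the estimates for $\cL^*$ on $M'$ and $M''$ to $\chi_1\sigma$ and $\chi_2\sigma$. The commutators, and the changes in the coefficients, tend to zero as operators from $L^2_2$ to $L^2$. So $\cL$ has a right inverse which is bounded independently of $T$. The Contraction Mapping Theorem completes the proof, as in Proposition \ref{circuit}.
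\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $k_0$ large, and an integer $m\geq2d+8$ with $t_{k_0}^{-3/2}\leq m\leq t_{k_0}^{-2}$. Then $M_k$ exists for every $k\geq k_0$.

Start with the cap on $\Sigma_{k_0}$ and attach $M_{k_0},M_{k_0+1},\ldots$ in turn, using Lemma \ref{join}. At each stage we can make the correction as small as we like. So we may arrange that the solutions converge smoothly on compact sets to a connected solution $M\subset\{s\geq-1\}$, on which $s$ is proper. We may also arrange two further properties.
\begin{itemize}
\item Each slab $M\cap\{T\leq s\leq T+1\}$ is $C^1$-close to a slab of the cap or of some $M_k$. In particular these slabs have uniformly bounded volume.
\item For each $k$, $M$ contains a graph of $C^1$ norm at most $t_k^3$ over a translate of a prescribed compact part of $M_k$.
\end{itemize}
We prescribe the part lying within time $k$ of those times at which the path is on the axis with $\frac c4\leq\epsilon\leq\frac c2$.

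Let $\mathbf{M}$ be the minimal submanifold given by Proposition \ref{lift}. It is smooth and properly immersed, hence complete, and $e^s$ is its distance from the origin. Its volume in $\{s\leq T\}$ is $O(e^{mT})$, so it has Euclidean volume growth.

Let $e$ be a point of the axis with $\frac c4\leq\epsilon\leq\frac c2$. Let $T_k$ be the time at which the $k$th circuit in $M$ passes $e$. Both $t_k$ and the speed of the path tend to zero. So the translates of $M$ by $-T_k$ converge to $\R\times N_e$ in $C^1$ away from the poles. The volume of $\{\rho\leq\alpha\}$ in a unit slab is $O(\alpha^5)$, so they also converge as varifolds. Therefore $\exp(-T_k)\mathbf{M}$ converges to the cone $\mathbf{C}_e$ on $F(N_e\times T^{m-6})$.

Finally, consider the second moment tensor $\int x\otimes x$ of the link of $\mathbf{C}_e$. The blocks $x_1,x_2,x_3$ rotate at the distinct speeds $\frac75,\frac15,1$ under one of the circles. Averaging over the torus and over $G$ therefore shows that the tensor is block diagonal, and scalar on each block. Its eigenvalues are $ae_1^2$, $ae_2^2$, $ae_3^2$ and $a'$, where $a,a'>0$ do not depend on $e$. So each congruence class contains only finitely many of the cones $\mathbf{C}_e$, and the theorem follows.
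\end{proof}

\begin{thebibliography}{99}

\bibitem{Alencar} H. Alencar, {\it Minimal hypersurfaces of $\R^{2m}$ invariant by ${\rm SO}(m)\times{\rm SO}(m)$}, Trans. Amer. Math. Soc. {\bf 337} (1993), 129--141.

\bibitem{AA} W. K. Allard and F. J. Almgren, {\it On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. {\bf 113} (1981), 215--265.

\bibitem{CL} T. C. Collins and Y. Li, {\it Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. {\bf 33} (2023).

\bibitem{Donaldson} S. K. Donaldson, {\it Floer Homology Groups in Yang--Mills Theory}, Cambridge University Press, 2002.

\bibitem{Fano} U. Fano, {\it Effects of configuration interaction on intensities and phase shifts}, Phys. Rev. {\bf 124} (1961), 1866--1878.

\bibitem{Frankel} T. Frankel, {\it On the fundamental group of a compact minimal submanifold}, Ann. of Math. {\bf 83} (1966), 68--73.

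\bibitem{Gallagher} P. Gallagher, {\it A criterion for uniqueness of tangent cones at infinity for minimal surfaces}, J. Geom. Anal. {\bf 29} (2019).

\bibitem{HS} R. Hardt and L. Simon, {\it Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. {\bf 362} (1985), 102--129.

\bibitem{Hsiang1} W.-Y. Hsiang, {\it Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. {\bf 118} (1983), 61--73.

\bibitem{Hsiang2} W.-Y. Hsiang, {\it On the construction of infinitely many congruence classes of imbedded closed minimal hypersurfaces in $S^n(1)$ $(n\geq3)$, I}, Duke Math. J. {\bf 55} (1987), 361--367.

\bibitem{HL} W.-Y. Hsiang and H. B. Lawson, {\it Minimal submanifolds of low cohomogeneity}, J. Differential Geom. {\bf 5} (1971), 1--38.

\bibitem{Ilmanen} T. Ilmanen, {\it Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. {\bf 108} (1994), no. 520.

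\bibitem{Kiselman} C. O. Kiselman, {\it Tangents of plurisubharmonic functions}, in International Symposium in Memory of Hua Loo Keng, Vol. II, Springer, 1991.

\bibitem{Kolar} J. Kol\'a\v{r}, {\it Non-unique conical and non-conical tangents to rectifiable stationary varifolds in $\R^4$}, Calc. Var. Partial Differential Equations {\bf 54} (2015).

\bibitem{Li} Y. Li, {\it Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.

\bibitem{Lotay} J. D. Lotay, {\it Desingularization of coassociative 4-folds with conical singularities}, Geom. Funct. Anal. {\bf 18} (2009), 2055--2100.

\bibitem{SS} R. Schoen and L. Simon, {\it Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. {\bf 34} (1981), 741--797.

\bibitem{Simon1} L. Simon, {\it Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. {\bf 118} (1983), 525--571.

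\bibitem{Simon2} L. Simon, {\it Isolated singularities of extrema of geometric variational problems}, in Lecture Notes in Math. {\bf 1161}, Springer, 1985, 206--277.

\bibitem{Simon3} L. Simon, {\it Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. {\bf 2} (1994), 1--33.

\bibitem{Sz} G. Sz\'ekelyhidi, {\it Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

\bibitem{White} B. White, {\it Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. {\bf 26} (1992), 125--129.

\end{thebibliography}

\end{document}
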